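\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\U}{{\mathbb U}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\eps}{\epsilon}
\newcommand{\de}{{\mathrm d}}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\EX}{{\mathbf E}}
\newcommand{\sm}{\setminus}
\newcommand{\ol}{\overline}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title{The nested simple conformal loop ensembles on Riemann surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For each $\kappa\in(8/3,4]$, we construct the nested conformal loop ensemble CLE$_\kappa$, with its non-contractible loops, on every compact Riemann surface with or without boundary. We prove that these are the only non-empty families of random disjoint simple loops on surfaces that are conformally invariant and satisfy the restriction property. The M\"obius-invariant ensemble of Kemppainen and Werner is the case of the sphere.
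\end{abstract}

\section{Introduction}

The simple conformal loop ensembles CLE$_\kappa$, $\kappa\in(8/3,4]$, are random families of disjoint simple loops in a simply connected domain \cite{Sh,SW}. Sheffield and Werner characterized them by conformal invariance and a restriction property, and realized them as the outer boundaries of the outermost clusters of a Brownian loop soup. Filling each loop with an independent copy, and iterating, gives the \emph{nested} CLE$_\kappa$.

Kemppainen and Werner \cite{KW} proved that the full-plane limit of the nested CLE$_\kappa$ is invariant under $z\mapsto1/z$, so that it is a law on the Riemann sphere $\hat\C$. Gwynne, Miller and Qian \cite{GMQ} proved the same for the non-simple ensembles, $\kappa\in(4,8)$. The loop $O(n)$ models that CLE should describe make sense on any surface (see \cite{DSZ} for the torus), and one therefore expects the sphere to be one case of a general statement. Beyond the disc and the sphere, the closest results are the following.
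\begin{itemize}
\item CLE in an annulus has been defined without non-contractible loops in \cite{SWW}, and with them in \cite{GMQ,ARS} by conditioning a CLE in the disc. Such a conditioning cannot produce a surface of positive genus.
\item There is a natural measure on \emph{single} loops on surfaces, conjectured by Kontsevich and Suhov \cite{KS} after Werner's work on $\kappa=8/3$ \cite{W}, and constructed by Zhan \cite{Zh}. It is unique \cite{BJ,CG}, and on the sphere it is a multiple of the intensity measure of CLE \cite{ACSW}.
\end{itemize}
To our knowledge, CLE has not been constructed in positive genus. The purpose of this paper is to construct it, and to characterize it, on all surfaces at once.

\medbreak
By a \emph{surface} we mean a connected Riemann surface $V$ that is either compact (we then say \emph{closed}) or conformally equivalent to the interior of a compact Riemann surface $\ol V$ with boundary $\partial V$. Diameters refer to a smooth metric on $\ol V$. A \emph{configuration} $\Gamma$ is a collection of disjoint simple loops in $V$ that is locally finite: for each $\eps>0$, finitely many loops have diameter larger than $\eps$. We use the same symbol for a collection of loops and for the union of these loops.

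A closed set $K\subset V$ is \emph{admissible} if $K\cup\partial V$ has finitely many connected components, none of which is a point. Let $\Gamma^K$ be the set of loops of $\Gamma$ that meet $K$, and let $V^*=V\sm(K\cup\Gamma^K)$. The components of $V^*$ are surfaces, and all but finitely many are discs. We consider families $(P_V)$ of probability measures on configurations, one for each surface, with two properties:
\begin{itemize}
\item \emph{Conformal invariance.} A conformal bijection from $V$ onto $V'$ maps $P_V$ to $P_{V'}$.
\item \emph{Restriction.} For every $V$ and every admissible $K$, conditionally on $\Gamma^K$, the configurations in the components $W$ of $V^*$ are independent, with laws $P_W$.
\end{itemize}
For an open set $O$ whose components are surfaces, $P_O$ denotes the product over the components. The unit disc is denoted by $\U$.

\begin{theorem}\label{main}
For each $\kappa\in(8/3,4]$, there is exactly one conformally invariant family $(P_V)$ with the restriction property for which $P_\U$ is the nested CLE$_\kappa$. The only other conformally invariant family with the restriction property is the one that has no loops.
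\end{theorem}

The law $P_{\hat\C}$ is that of \cite{KW}. No continuity in the conformal structure is assumed. Since no loop goes through a given point, punctures can be filled in, so the theorem defines CLE$_\kappa$ on every Riemann surface with finitely generated fundamental group. We do not treat surfaces of infinite topological type, nor the range $\kappa\in(4,8)$.

The laws $P_V$ are explicit. Let $\mu_V$ be the SLE$_\kappa$ loop measure on $V$, normalized as in Section~\ref{sec:mu}, and let
\begin{equation}\label{muk}
\mu_V^{(k)}(\de\gamma_1,\dots,\de\gamma_k)=\mu_V(\de\gamma_1)\,\mu_{V\sm\gamma_1}(\de\gamma_2)\cdots\mu_{V\sm(\gamma_1\cup\dots\cup\gamma_{k-1})}(\de\gamma_k).
\end{equation}

\begin{theorem}\label{palmthm}
There are conformal invariants $z(V)\in(0,\infty)$, $V\neq\hat\C$, equal to $1$ for discs and extended multiplicatively to disjoint unions, with the following property. Under $P_V$, the intensity measure of $k$-tuples $\gamma$ of distinct loops is
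$$\frac{z(V\sm\gamma)}{z(V)}\,\mu_V^{(k)}(\de\gamma),$$
and the conditional law of the other loops given $\gamma$ is $P_{V\sm\gamma}$. Moreover, for some constants $C$ and $M$ depending on $V$ and $\kappa$, the probability that there are exactly $k$ non-contractible loops is at most $CM^k/k!$.
\end{theorem}

The main obstacle is the finiteness of $z(V)$. The central charge is positive in our range, so the Brownian loop factor in the definition of SLE on a surface makes the curve attract itself. For chordal SLE in multiply connected domains, the corresponding finiteness question was raised by Lawler \cite{La0}. He settled it for annuli \cite{La}, and Aru and Bordereau settled further cases \cite{AB}. We will prove the following bound, where $h=(6-\kappa)/(2\kappa)$.

\begin{theorem}\label{mass}
Let $W$ be a hyperbolic surface whose injectivity radius is everywhere at least $\delta$. For each non-trivial free homotopy class $\alpha$, whose geodesic has length $\ell_W(\alpha)$,
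$$\mu_W(\gamma\in\alpha)\le C\,e^{-h\,\ell_W(\alpha)}.$$
The constant depends only on $\kappa$ and $\delta$ if $W$ has a boundary, and on $\kappa$ and $W$ if $W$ is closed.
\end{theorem}

Several of our tools come from earlier work. The intensity of cluster boundaries is the central object of \cite{KW}. Lifting SLE to a covering space is used for the annulus in \cite{La}, and the monotonicity of the Poisson kernel is used to bound partition functions of multiple SLE in \cite{KL}. Uniqueness by resampling is the strategy of \cite{GMQ}.

Section~2 sets up loop soups and loop measures on surfaces. In Section~3 we construct $P_V$ and prove the restriction property, assuming that $z(V)$ is finite. Section~4 proves uniqueness. Theorem~\ref{mass} and the finiteness of $z(V)$ are proved in Section~5, which does not depend on them or on Sections~3.2--4.

\section{Loop soups and loop measures on surfaces}

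From now on, except in Section~\ref{sec:class}, $\kappa\in(8/3,4]$ is fixed and $c=(6-\kappa)(3\kappa-8)/(2\kappa)\in(0,1]$. In this section $V\ne\hat\C$. An open set $O\subset V$ is \emph{regular} if $V\sm O$ is admissible. A simple loop in $O$ is \emph{essential} if it is not contractible in $O$. Otherwise it bounds a unique disc $D_\gamma\subset O$.

\subsection{Loop soups}

Let $\Lambda_O$ be $c/2$ times the Brownian loop measure of \cite{LW} in $O$. It is conformally invariant. Unless $O$ is closed, the loops of diameter larger than $\eps$ have finite mass, and we let $S_O$ be the law of the Poisson process with intensity $\Lambda_O$, which we call the soup. We write $\Lambda_O(A,B)$ for the mass of the loops that meet both $A$ and $B$.

On a closed surface a normalization is needed, as in \cite{FL}. Use the metric of constant curvature and unit area, and call a loop \emph{long} if its duration exceeds $1$, and \emph{short} otherwise. Long loops have infinite mass, but those that avoid a given non-degenerate continuum have finite mass, by the spectral gap. Define the $\sigma$-finite measure $S_V$ by taking the short loops to be Poissonian and giving the finite set of long loops the unnormalized weight $\sum_n(\Lambda_V|_{\rm long})^{\otimes n}/n!$. For a set $E$ of loops, put
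$$\Lambda^*_V(E)=\Lambda_V(E\cap{\rm short})-\Lambda_V({\rm long}\sm E)$$
when both terms are finite. The restriction of $S_V$ to the event that no loop is in $E$ is then $e^{-\Lambda_V^*(E)}$ times the law of the Poisson process on the complement of $E$. This is the usual formula for a soup, with $\Lambda^*$ in place of $\Lambda$. Accordingly, \emph{on a closed surface, $\Lambda_V(A,B)$ denotes the $\Lambda_V^*$-mass of the loops that meet $A$ and $B$}. In all cases,
\begin{equation}\label{add}
\Lambda_O(A\cup A',B)=\Lambda_O(A,B)+\Lambda_{O\sm A}(A',B).
\end{equation}
For infinite measures, ``almost surely'' means almost everywhere, and conditional laws are disintegrations.

We use the following facts from \cite[Section 9]{SW} about the soup in a Jordan domain. Almost surely, the closures of the clusters are disjoint compact subsets of the domain and do not contain a given point. For each $\eps$, the maximal number of chains of loops of diameter larger than $\eps$ with no loop in common has an exponential tail. The outer boundaries of the outermost clusters form a CLE$_\kappa$.

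Call a cluster in $O$ \emph{trivial} if its closure lies in a simply connected subdomain of $O$. It then has a filling and an outer boundary.

\begin{lemma}\label{clusters}
Let $O\subset V$ be regular. Almost surely under $S_O$:
\begin{itemize}
\item[(i)] for each $\eps$, finitely many clusters have diameter larger than $\eps$;
\item[(ii)] the closures of the clusters are disjoint compact subsets of $O$;
\item[(iii)] the outer boundary of each trivial cluster is a simple loop.
\end{itemize}
Moreover, (iv) the event that all clusters have diameter less than $\eps$ has positive measure. If $V$ has a boundary, its probability is bounded below uniformly in $O$.
\end{lemma}

\begin{proof}
Cover $\ol V$ by finitely many coordinate discs and half-discs $B_i$, so that each ball of some radius $3\delta$ lies in one of them. Call a loop \emph{big} if its diameter exceeds $\delta$. There are finitely many big loops.

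For $\eps<\delta$, a cluster of diameter larger than $\eps$ contains a big loop, or a chain of diameter larger than $\eps$ that stays in some $B_i$. This gives (i).

For (ii), conformal invariance allows us to take $O=V$. Let $x$ be in the closure of a cluster $C$, and choose $B_i$ containing the ball of radius $3\delta$ around $x$. We claim that $x$ lies on a big loop of $C$, or in the closure of a cluster of the soup in $B_i$ that is part of $C$. If not, $x$ is a limit of distinct clusters of the soup in $B_i$ that are parts of $C$. Their diameters tend to $0$, and each meets a loop of $C$ that leaves $B_i$. Such a loop is big, so $x$ lies on a big loop of $C$, a contradiction.

The claim shows that $x\in V$. It also reduces disjointness to the planar statement and to the following fact: a Brownian loop that hits the closure of an independent non-degenerate connected set hits the set itself. This holds because it makes small circuits around the hitting point.

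By (i) and (ii), a trivial cluster is an outermost cluster of the soup in any sufficiently small simply connected neighborhood of its filling. Taking this neighborhood in a countable family gives (iii).

A given point of $\ol V$ is almost surely in no closure. By (i), it has a neighborhood that, with positive probability, meets no cluster of diameter at least $\eps$. A finite cover and the FKG inequality give (iv) for $V$, and the event is decreasing, so it passes to $O$. If $V$ is closed, apply this to the short loops and require that there be no long loop.
\end{proof}

We will also use the strong Markov property of the soup in the following standard form. Let $\mathcal F(\omega)$ be a countable family of non-polar closed sets, such that the loops of $\omega$ that meet $F$ decide whether $F\in\mathcal F(\omega)$. Under $S_O(\de\omega)\sum_{F\in\mathcal F(\omega)}$, conditionally on $F$ and on the loops that meet it, the other loops form a soup in $O\sm F$. To see this, replace $F$ by the union of the cells of a fine grid that it meets. This union takes countably many values, and each value is decided by the loops that meet it. Then refine the grid.

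\subsection{The SLE loop measure}\label{sec:mu}

Zhan \cite[Sections 4 and 5]{Zh} constructs a measure $\mu_{\hat\C}$ on simple loops and defines, in planar domains $A$,
$$\mu_A=\ind_{\gamma\subset A}\,e^{\Lambda^*(\gamma,\hat\C\sm A)}\mu_{\hat\C}.$$
Here $\Lambda^*$ is $c/2$ times the normalized loop measure of \cite{FL}, and it satisfies \eqref{add}. He proves that the family $(\mu_A)$ is conformally invariant. Every simple loop on a surface has an annular neighborhood. By \eqref{add}, there is therefore a unique conformally invariant extension to surfaces with
\begin{equation}\label{cov}
\mu_{O'}(\de\gamma)=\ind_{\gamma\subset O'}\,e^{\Lambda_O(\gamma,O\sm O')}\mu_O(\de\gamma)\qquad(O'\subset O).
\end{equation}
On a disconnected set, $\mu_O$ is the sum over the components. These measures do not charge the loops through a given point.

The uniqueness theorem of \cite{BJ,CG} can be stated as follows. A non-zero conformally invariant family of measures on simple loops in \emph{simply connected} domains, which satisfies \eqref{cov} and gives finite mass to the loops of diameter larger than $\eps$ in a compact set, is a constant multiple of $(\mu_D)$. We fix the multiplicative constant in $\mu$ by the next lemma.

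\begin{lemma}\label{boundary}
For a suitable normalization of $\mu$, the following holds in every regular $O$. Under $S_O(\de\omega)$ times the counting measure on trivial clusters, the outer boundary $\gamma$ of the cluster has law $\mu_O$ restricted to contractible loops. Given $\gamma$, the loops in $O\sm\ol{D_\gamma}$ form a soup.
\end{lemma}

\begin{proof}
The second statement is the strong Markov property for the family of fillings. Let $m_O$ be the law of $\gamma$, and let $D\subset O$ be simply connected. A loop $\gamma\subset D$ is the outer boundary of a cluster of $\omega$ if and only if it is one for the soup in $D$ and no loop that leaves $D$ meets $\gamma$. Hence $m_D$ and $m_O$ are related by \eqref{cov}.

In $\U$, the intensity of the non-nested CLE is $m_\U(\de\gamma)$ times the probability that no cluster of a soup in $\U\sm\ol{D_\gamma}$ surrounds $\gamma$. By Lemma~\ref{clusters}(iv), we get
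\begin{equation}\label{compare}
\ind_{{\rm diam}\,\gamma\ge\eps}\,m_\U(\de\gamma)\le C(\eps)\times\big(\text{intensity of the non-nested CLE}_\kappa\big).
\end{equation}
In particular the left-hand side has finite mass. By the uniqueness theorem, we can normalize $\mu$ so that $m_D=\mu_D$ for simply connected $D$. The general case follows from \eqref{cov}.
\end{proof}

By \eqref{add}, the measures $\mu_O^{(k)}$ of \eqref{muk} also satisfy \eqref{cov}, where $\gamma$ now stands for the union of the $k$ loops. Take for $O'$ a disjoint union of annuli, one around each loop. There $\mu_{O'}^{(k)}$ is a product measure, and it follows that $\mu_O^{(k)}$ is symmetric. We can thus define a measure on finite sets of disjoint loops by
$$M_O=\sum_{k\ge0}\frac1{k!}\,\mu_O^{(k)}.$$
It satisfies \eqref{cov}, with the factor $1$ for the empty set, and
\begin{equation}\label{split}
\int M_O(\de\gamma)\sum_{\beta\subset\gamma}F(\beta,\gamma\sm\beta)=\int M_O(\de\beta)\int M_{O\sm\beta}(\de\gamma')\,F(\beta,\gamma').
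\end{equation}

\section{CLE on surfaces and the restriction property}

\subsection{Definition and roadmap}

Let $V\neq\hat\C$ and let $O\subset V$ be regular. Restrict $S_O$ to the event that all clusters are trivial. Keep the outer boundaries of the outermost clusters, and fill each of them with an independent nested CLE. This defines a measure $Q_O$ on collections of contractible loops.

Its mass $|Q_O|$ is positive by Lemma~\ref{clusters}(iv), and it is at most $1$ if $O$ is not closed. If $O=V$ is closed, it is at most $e^{-\Lambda_V^*(E)}$, where $E$ is the set of loops that are not null-homotopic. This is finite: the heat kernel of the universal cover is $O(1/t)$ on the diagonal, so the long null-homotopic loops have finite mass.

We now add the essential loops, and put
\begin{equation}\label{defZ}
\int Z_O(\de\Gamma)F(\Gamma)=\int M_O(\de\gamma)\,\ind_{\{\text{all loops of }\gamma\text{ are essential}\}}\int Q_{O\sm\gamma}(\de\Gamma')\,F(\gamma\cup\Gamma').
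\end{equation}
Let $z(O)$ be the total mass of $Z_O$. In a disc, $Z_O=Q_O$ is the nested CLE. In general, $Z_O$ is the product of the measures of the components. The proof of the following fact is deferred to Section~5.

\begin{proposition}\label{finite}
For each $V\ne\hat\C$ there is $M<\infty$ such that, for every finite, possibly empty, set $\gamma$ of disjoint essential loops,
$$\mu_{V\sm\gamma}(\text{loops that are essential in }V)\le M.$$
If $V$ is an annulus, $M$ depends only on $\kappa$ and on an upper bound for the modulus.
\end{proposition}

By \eqref{muk}, the terms of \eqref{defZ} with $k\ge1$ essential loops then have mass at most $M^k/k!$. Hence $0<z(V)<\infty$, and we define
$$P_V=Z_V/z(V).$$
This family is conformally invariant by construction. The next lemma completes the proof of Theorem~\ref{palmthm}.

\begin{lemma}\label{palm}
For every non-negative measurable $F$,
\begin{equation}\label{eqpalm}
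\int Z_O(\de\Gamma)\sum_{\beta\subset\Gamma\ {\rm finite}}F(\beta,\Gamma\sm\beta)=\int M_O(\de\beta)\int Z_{O\sm\beta}(\de\Gamma')\,F(\beta,\Gamma').
\end{equation}
\end{lemma}

\begin{proof}
By iteration, it is enough to mark a single loop $\gamma$. Let $\xi$ be the set of the other loops of $\Gamma$ that are essential in $O\sm\gamma$. We claim that the triple formed by $\gamma$, $\xi$ and the remaining loops has law
\begin{equation}\label{triple}
\mu_O(\de\gamma)\,M_{O\sm\gamma}(\de\xi)\,Q_{O\sm(\gamma\cup\xi)},
\end{equation}
restricted to those $\xi$ that are essential in $O\sm\gamma$. This is the desired identity.

If $\gamma$ is essential, $\xi$ consists of the other essential loops of $O$, and the claim follows from \eqref{defZ} and \eqref{split}.

Suppose that $\gamma$ is contractible. Consider first a regular set $W$ and a marked outermost loop $\gamma_1$ under $Q_W$. A trivial cluster with boundary $\gamma_1$ is outermost, and all other clusters are trivial, exactly when all clusters outside $\gamma_1$ are trivial in $W\sm\ol{D_{\gamma_1}}$. By Lemma~\ref{boundary}, $\gamma_1$ and the other loops therefore have law $\mu_W(\de\gamma_1)\,Q_{W\sm\gamma_1}$, restricted to contractible $\gamma_1$.

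Now $\xi$ consists of the set $\xi_0$ of essential loops of $O$ and of the loops $\gamma_1,\dots,\gamma_j$ that surround $\gamma$, listed from the outside in. Apply the last formula in $O\sm\xi_0$, then in $D_{\gamma_1}$, and so on up to $D_{\gamma_j}$. We obtain the law
$$M_O(\de\xi_0)\,\mu^{(j+1)}_{O\sm\xi_0}(\de\gamma_1,\dots,\de\gamma_j,\de\gamma)\,Q_{O\sm(\gamma\cup\xi)}.$$
A set of $j$ nested loops has only one such ordering, so the symmetry of the measures $\mu^{(k)}$ turns this into \eqref{triple}.
\end{proof}

In particular, the expected number of loops of diameter at least $\eps$ in the nested CLE in $\U$ is $\int\mu_\U(\de\gamma)\ind_{{\rm diam}\,\gamma\ge\eps}\,z(\U\sm\gamma)$. This is finite by \eqref{compare} and the last assertion of Proposition~\ref{finite}. Together with Lemma~\ref{clusters}(i), it shows that $Z_O$ is carried by locally finite configurations.

\subsection{The restriction property}

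\begin{proposition}\label{restr}
Let $O\subset V$ be regular, let $K$ be admissible, and write $O^*=O\sm(K\cup\Gamma^K)$. There is a measure $N_O$ such that
\begin{equation}\label{fact}
Z_O(\de\Gamma)=N_O(\de\Gamma^K)\,Z_{O^*}\big(\de(\Gamma\sm\Gamma^K)\big).
\end{equation}
If $O'\subset O$ is regular and $O\sm O'$ is at positive distance from $K\cap O$, then
\begin{equation}\label{covN}
N_{O'}=\ind_{\Gamma^K\subset O'}\,e^{\Lambda_O(K\cup\Gamma^K,\,O\sm O')}\,N_O.
\end{equation}
\end{proposition}

\begin{proof}
We may assume that $K\neq\emptyset$. Let $E$ be the event that all the loops that avoid $K$ are contractible in $O^*$. We first construct measures $N_O$ that satisfy \eqref{covN} and
\begin{equation}\label{factE}
Z_O|_E=N_O(\de\Gamma^K)\,Q_{O^*}.
\end{equation}
Since $0<|Q_{O^*}|\le1$, this identity determines $N_O$, which thus does not depend on the auxiliary choice that follows.

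Take $\eps$ smaller than the diameters of all components of $K\cup\partial V$, $\ol V\sm O$ and $\ol V\sm O'$. Take it also so small that a simple loop of diameter at most $\eps$ bounds a disc of the same diameter. Call such loops, and clusters of diameter at most $\eps$, \emph{small}. A small loop in $O$ is contractible in $O$. If it avoids $K$, then so does its disc.

\medbreak\noindent\emph{1. The large loops that meet $K$.}
Let $\beta$ be the finite set of loops that meet $K$ and are not small, and let $W=O\sm\beta$. By \eqref{eqpalm}, $Z_O|_E$ is obtained by choosing $\beta$ according to $M_O$, restricted to sets of such loops, and then choosing the other loops according to $Z_W$ restricted to
$$E'=E\cap\{\text{all loops that meet $K$ are small}\}.$$
On $E'$ no loop is essential in $W$, so we can replace $Z_W$ by $Q_W$.

\medbreak\noindent\emph{2. The small loops that meet $K$.}
Consider the soup in $W$. Let $A$ be the event that all clusters whose closure meets $K$ are small. On $A$, let $F$ be the union of $K$ and of the fillings of these clusters. We claim that
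\begin{equation}\label{events}
\{\text{all clusters are trivial in }W\}\cap E'=A\cap\{\text{all clusters in $W\sm F$ are trivial in }W\sm F\}.
\end{equation}

Assume the left-hand side. Consider an outermost cluster whose filling meets $K$. Its boundary meets $K$, since it would otherwise be essential in $O^*$. Hence it is small, and $A$ holds. The fillings of the other outermost clusters avoid $K$, and therefore $F$. All clusters in $W\sm F$ lie in these fillings, so they are trivial in $W\sm F$.

Assume the right-hand side. Every loop of the configuration either bounds a disc in $W\sm F$, or lies in one of the small fillings. In the first case it avoids $K$ and is contractible in $O^*$. In the second case it is small, and it is contractible in $O^*$ if it avoids $K$. This proves \eqref{events}.

Let $n_W$ be the law on $A$, under $S_W$, of the family of maximal fillings that make up $F$. By the strong Markov property and \eqref{events}, $Q_W|_{E'}$ is obtained by choosing these fillings according to $n_W$, the configuration in $W\sm F$ according to $Q_{W\sm F}$, and an independent nested CLE in each filling.

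In such a filling $D$, every component of $K\cap\ol D$ meets $\partial D$. Explore the outermost CLE loops in $D$ that meet $K$. The unexplored components are simply connected, and they contain independent CLEs by the strong Markov property. Repeat this inside each discovered loop. A given point of $D\sm K$ is surrounded by finitely many loops that meet $K$, so each component of $O^*$ in $D$ is found after finitely many rounds. Given the loops that meet $K$, these components therefore contain independent nested CLEs.

This proves \eqref{factE}. The measure $N_O$ is described by $M_O(\de\beta)\,n_{O\sm\beta}$, followed by a probability kernel that depends only on the fillings and on $K$.

\medbreak\noindent\emph{3. Changing the domain.}
Suppose that $\beta\subset O'$. A family of fillings in $O'$ is produced by the soup in $O\sm\beta$ if and only if it is produced by the soup in $O'\sm\beta$ and no loop meets both $F$ and $O\sm O'$. Hence
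$$n_{O'\sm\beta}=\ind_{\{\text{fillings}\,\subset\, O'\}}\,e^{\Lambda_{O\sm\beta}(F,\,O\sm O')}\,n_{O\sm\beta}.$$
Multiply this by the relation \eqref{cov} between $M_{O'}$ and $M_O$. By \eqref{add}, the total exponent is $\Lambda_O(\beta\cup F,O\sm O')$. It equals $\Lambda_O(K\cup\Gamma^K,O\sm O')$, because a loop that comes from $O\sm O'$ cannot enter a filling without meeting its boundary. This is \eqref{covN}.

\medbreak\noindent\emph{4. The essential loops of $O^*$.}
For a general configuration, let $\gamma$ be the set of loops that avoid $K$ and are essential in $O^*$. It is finite, since such loops are not small. A loop disjoint from $\gamma$ is contractible in $O^*$ if and only if it is contractible in $O^*\sm\gamma$. By \eqref{eqpalm}, and by \eqref{factE} in $O\sm\gamma$,
$$Z_O=M_O(\de\gamma)\,N_{O\sm\gamma}(\de\Gamma^K)\,\ind_{\{\gamma\text{ essential in }O^*\}}\,Q_{O^*\sm\gamma}.$$
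By \eqref{covN} and then \eqref{cov}, for $\gamma$ disjoint from $K$,
$$M_O(\de\gamma)\,N_{O\sm\gamma}(\de\Gamma^K)=N_O(\de\Gamma^K)\,\ind_{\gamma\subset O^*}\,e^{\Lambda_O(\gamma,\,O\sm O^*)}M_O(\de\gamma)=N_O(\de\Gamma^K)\,M_{O^*}(\de\gamma).$$
Comparing with \eqref{defZ} gives \eqref{fact}.
\end{proof}

Identity \eqref{fact} is the restriction property for $V\neq\hat\C$. Since $z$ is positive and finite, \eqref{covN} has the following consequence.

\begin{corollary}\label{ac}
In the setting of \eqref{covN}, the law of $\Gamma^K$ under $P_{O'}$ is equivalent to its law under $P_O$ restricted to $\{\Gamma^K\subset O'\}$.
\end{corollary}

\subsection{The sphere}

Let $B_r$ be the disc of radius $r$ around the origin. We take two facts from \cite{KW}. First, for simply connected domains whose conformal radius at $0$ tends to infinity, the law of the nested CLE loops contained in $B_r$ converges in total variation, uniformly in the domains. Second, the limiting law on the plane is M\"obius invariant. We call it $P_{\hat\C}$.

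To check the restriction property, let $K\neq\emptyset$ be admissible. We may assume that $\infty\in K$. Take $s$ so large that $B_s$ contains the bounded components of $K$ and meets the unbounded one. Let $A_r$ be the event that some loop in $B_r$ surrounds $B_s$. Such a loop meets $K$. On $A_r$, the components of $V^*$ that meet $B_s$ are therefore determined by the loops in $B_r$ that meet $K$.

Let $f$ be a bounded function of these loops, and let $g$ be a bounded function of the loops in $B_s$ that avoid $K$. For the nested CLE in a large disc $B_R$, Proposition~\ref{restr} gives
$$\EX[f\,\ind_{A_r}\,g]=\EX[f\,\ind_{A_r}\,P_{V^*}(g)].$$
Both integrands depend only on the loops in $B_r$, so the identity also holds under $P_{\hat\C}$. Letting $r\to\infty$, and then $s\to\infty$, gives the restriction property. This completes the existence part of Theorem~\ref{main}.

\section{Uniqueness}

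Let $(P'_V)$ be a conformally invariant family with the restriction property. Until Section~\ref{sec:class} we assume that $P'_\U=P_\U$, and we show that $P'_V=P_V$ for all $V$.

\subsection{Resampling}

For admissible $K$, let $T_K$ be the Markov kernel that keeps $\Gamma^K$ and resamples the other loops according to $P_{V^*}$. It preserves $P_V$. It also preserves $P'_V$ whenever the two families are known to agree on the components of $V^*$.

Given a countable set of kernels, say that $\Gamma$ \emph{leads to} a set $A$ if $T(\Gamma,A)>0$ for some finite product $T$ of these kernels. If $\Gamma$ leads to a set all of whose elements lead to $A$, then $\Gamma$ leads to $A$. We use the following classical criterion.

\begin{lemma}\label{irred}
Suppose that there is a non-zero measure $\rho$ such that every $\Gamma$ leads to every set of positive $\rho$-measure. Then at most one probability measure is invariant under all the kernels.
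\end{lemma}

\begin{proof}
If two such measures differ, the positive and negative parts of their difference are invariant, non-zero, and carried by complementary sets $A$ and $A^c$. Some point then does not lead to $A^c$, and some point does not lead to $A$. But one of these two sets has positive $\rho$-measure.
\end{proof}

\subsection{Surfaces with boundary}

Let $V$ have a boundary and not be a disc. Choose a finite union $K_1$ of disjoint crosscuts such that $V\sm K_1$ is simply connected, and a parallel copy $K_2$ disjoint from $K_1$. Every essential loop meets both. Let $\mathcal T$ consist of $T_{K_1}$, $T_{K_2}$ and the kernels $T_{V\sm U}$, where $U$ runs through a countable family of smooth discs such that each contractible loop lies in one of them. These kernels resample only in simply connected domains. Thus they preserve $P'_V$, and they do not change the set of essential loops.

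\medbreak\noindent\emph{1. The contractible loops given the essential ones.}
Fix a finite set $\gamma$ of disjoint essential loops, and put $O=V\sm\gamma$. We work with the configurations whose set of essential loops is $\gamma$.

For any $\delta>0$, each such configuration leads to the set $G_\delta$ where all contractible loops have diameter less than $\delta$. Indeed, only finitely many contractible loops are larger. Resampling in a disc $U$ that contains one of them removes it, and with positive probability it creates no new one, by Lemma~\ref{clusters}(iv).

Take $\delta$ smaller than a third of the distance between $K_1$ and $K_2$, and smaller than the diameter of any essential loop. Start from $\Gamma\in G_\delta$ and apply $T_{K_1}$. This samples $P_{O'}$, where $O'=O\sm(K_1\cup\Gamma^{K_1})$, and $O\sm O'$ is at distance more than $\delta$ from $K_2$. Apart from $\gamma$, all the loops that now meet $K_2$ are new. By Corollary~\ref{ac}, their law is equivalent to their law under $P_O$ restricted to the event that they lie in $O'$.

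Next apply $T_{K_2}$. By Proposition~\ref{restr}, the resulting law charges every set that is charged by the following measure $\rho_\gamma$, which does not depend on $\Gamma$: add to $\gamma$ a sample of $P_O$, restricted to the event that its loops meeting $K_2$ have diameter less than $\delta$. This measure is non-zero by Lemma~\ref{clusters}(iv).

By Lemma~\ref{irred}, at most one law with essential loops $\gamma$ is invariant under $\mathcal T$. By Proposition~\ref{restr} in $O$, adding to $\gamma$ a sample of $Q_O/|Q_O|$ gives such a law. Hence, under $P'_V$, the conditional law of the contractible loops given $\gamma$ is $Q_{V\sm\gamma}/|Q_{V\sm\gamma}|$. In particular it is absolutely continuous with respect to $P_{V\sm\gamma}$.

\medbreak\noindent\emph{2. Resampling in annuli.}
Let $U\subset U^+$ be smooth, relatively compact annuli with the same essential core, with $\ol U\subset U^+$. Put $U^*=U\sm\Gamma^{\partial U}$. Let $H$ be the event that all loops that meet $\partial U$ are contractible and contained in $U^+$. We claim that
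\begin{equation}\label{good}
P'_{U^*}=P_{U^*}\qquad P'_V\text{-almost surely on }H.
\end{equation}

Embed $U^+$ conformally in $\U$. Both $P'_{U^*}$ and $P_{U^*}$ are conditional laws of the same nested CLE in $\U$, given the loops that meet $\U\sm U$. So they agree for almost every $\Gamma^{\partial U}$ under $P_\U$.

We transfer this statement by three applications of Corollary~\ref{ac}, with $K=\partial U$. It holds under $P_{U^+}$. It then holds under $P_V$ on the event $\Gamma^{\partial U}\subset U^+$. It then holds under $P_{V\sm\gamma}$ on this event, for each $\gamma$ that avoids $\partial U$. Step~1 now gives \eqref{good}.

Consequently, the kernel that applies $T_{V\sm U}$ on $H$, and does nothing otherwise, preserves both $P_V$ and $P'_V$. Add these kernels to $\mathcal T$, for a countable family of pairs $(U,U^+)$ such that each essential loop lies in some $U$ with $U^+$ in an arbitrarily small neighborhood of the loop.

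\medbreak\noindent\emph{3. Removing the essential loops.}
Suppose that $\Gamma$ has an essential loop. Choose $U$ containing it, with $U^+$ disjoint from the other essential loops. By Step~1, $\Gamma$ leads to $G_\delta$, which is contained in $H$ if $\delta$ is small. Resampling in $U^*$ removes the chosen loop, and creates no essential loop with probability at least $|Q_{U^*}|/z(U^*)>0$. By induction, $\Gamma$ leads to the configurations with no essential loop, and so to every set charged by $\rho_\emptyset$. Lemma~\ref{irred} gives $P'_V=P_V$.

\subsection{Closed surfaces}

Let $V\neq\hat\C$ be closed. By the previous subsection, $T_K$ preserves $P'_V$ for each closed disc $K$. Use a countable family of such discs whose interiors form a base of the topology.

Let $\Gamma$ be a configuration and let $P_V(A)>0$. Fix a disc $K_1$, and a point $x$ outside the closed set $F=K_1\cup\Gamma^{K_1}$. Under $P_V$, no loop goes through $x$. By local finiteness, there is a disc $K_2$ around $x$, disjoint from $F$, such that
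$$P_V\big(A\cap\{\text{no loop meets both $K_2$ and }F\}\big)>0.$$
By Corollary~\ref{ac} with $O'=V\sm F$, applying $T_{K_1}$ and then $T_{K_2}$ to $\Gamma$ gives a configuration in $A$ with positive probability. Lemma~\ref{irred}, with $\rho=P_V$, gives $P'_V=P_V$.

On the sphere, every loop avoids some disc of a countable family, and is then a loop of a CLE in a simply connected domain. Thus, under $P'_{\hat\C}$, no loop goes through $0$ or $\infty$. Take $K=\hat\C\sm B_R$, and let $D_R$ be the component of $V^*$ that contains $0$. Given $D_R$, the loops in it form a nested CLE. By scale invariance, $D_R$ has the law of $RD_1$. Letting $R\to\infty$ shows that $P'_{\hat\C}=P_{\hat\C}$.

\subsection{Identifying the law in the disc}\label{sec:class}

We now drop the assumption on $P'_\U$. If $P'_\U$ has no loops, then restriction shows that there are none in any annulus or disc. Every loop on a surface lies in an annulus from a countable family, so restriction shows that there are no loops on any surface.

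Otherwise, the outermost loops under $P'_\U$ are non-trivial and satisfy the conformal invariance and restriction axioms of \cite{SW}. By the characterization theorem of that paper, they form a CLE$_\kappa$ for some $\kappa\in(8/3,4]$. It remains to identify the inside of these loops.

Let $\gamma$ be the outermost loop around $0$. Put $K_t=(-1,-1+t]$, and let $\tau_n$ be the first multiple of $2^{-n}$ for which $K_t$ meets $\gamma$. The event $\{\tau_n=t\}$ is determined by $\Gamma^{K_t}$. Let $D_n$ be the component containing $0$ of the complement of $K_{\tau_n}\cup\Gamma^{K_{\tau_n}}$, which exists for large $n$. Map $D_n$ conformally onto $\U$, fixing $0$ and with positive derivative there. By restriction, the image of the loops in $D_n$ has law $P'_\U$, and it is independent of $\gamma$ and of the loops outside $\gamma$.

By local finiteness, $D_n$ increases to $D_\gamma$, so the conformal maps converge locally uniformly. Hence, given $\gamma$ and all loops outside it, the loops inside $\gamma$ have law $P'_{D_\gamma}$. The same is true around every point of a countable dense set. So the insides of the outermost loops are conditionally independent conformal copies of $P'_\U$. Every loop has finitely many loops around it, and iteration shows that $P'_\U$ is the nested CLE$_\kappa$. This completes the proof of Theorem~\ref{main}, given Proposition~\ref{finite}.

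\section{Proof of the finiteness of $z(V)$}

\subsection{Chordal SLE in a homotopy class}

Let $x\neq y$ be boundary points of a simply connected domain $D$, each with a local coordinate. Let $H_D(x,y)$ be the boundary Poisson kernel, normalized by $H_\HH(x,y)=(x-y)^{-2}$. It is increasing in $D$. Let $\sigma_D$ be $H_D(x,y)^h$ times the law of chordal SLE$_\kappa$ from $x$ to $y$.

We recall the following from \cite{LSW}; see also \cite{La0}. Let $D'\subset D$ be simply connected and agree with $D$ near $x$ and $y$, and let $\beta$ be an SLE in $D$. Then
\begin{equation}\label{mart}
\left(\frac{H_{D'\sm\beta[0,t]}(\beta(t),y)}{H_{D\sm\beta[0,t]}(\beta(t),y)}\right)^h e^{\Lambda_D(\beta[0,t],\,D\sm D')}
\end{equation}
is a local martingale until $\beta$ leaves $D'$. The ratio, which does not depend on the coordinates, tends to $1$ as $t\to\infty$ if $\beta$ stays in $D'$. Moreover, $\sigma_D$ and $\sigma_{D'}$ are related by \eqref{cov}. Following Lawler, this relation defines a measure $\sigma_X$ on simple paths from $x$ to $y$ in any surface $X$ with boundary, and \eqref{cov} continues to hold.

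\begin{proposition}\label{chord}
Let $\pi:\U\to X$ be the universal covering. Fix a homotopy class of paths from $x$ to $y$, and let $\tilde x,\tilde y$ be the endpoints of a lift, with the lifted coordinates. The $\sigma_X$-mass of the class is at most $H_\U(\tilde x,\tilde y)^h$.
\end{proposition}

\begin{proof}
Let $G$ be the deck group, with identity $e$. Let $\beta$ be a path from $\tilde x$ to $\tilde y$, parametrized by half-plane capacity. Call it \emph{good} if $\pi$ is injective on it. For a Brownian loop $\ell$ in $\U$, let $t_g(\ell)$ be the first time at which $g\beta$ meets $\ell$. The self-attraction of a good path is measured by
$$I(\beta)=\Lambda_\U\big(\ell:\ t_g(\ell)<t_e(\ell)<\infty\text{ for some }g\ne e\big).$$

\medbreak\noindent\emph{1. The lift of $\sigma_X$ is at most $\ind_{\rm good}\,e^{I(\beta)}\sigma_\U$.}
Let $D\subset X$ be simply connected and agree with $X$ near $x$ and $y$. Let $\tilde D$ be its lift that contains $\beta$. On such paths, the density of the lift of $\sigma_X$ with respect to $\sigma_\U$ is
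$$\exp\big(\Lambda_\U(\beta,\U\sm\tilde D)-\Lambda_X(\pi\beta,X\sm D)\big).$$
The loops with $t_e=t$ are Brownian bubbles attached at $\beta(t)$, by the decomposition in \cite{LW}. Almost no such bubble goes through the given point $g\beta(t)$. So the loops with $t_g=t_e<\infty$ for some $g\neq e$ have mass zero.

It follows that $\pi$ maps $\Lambda_\U$, restricted to the loops with $t_e<t_g$ for all $g\neq e$, onto $\Lambda_X$ restricted to the null-homotopic loops that meet $\pi\beta$. If such a loop leaves $\tilde D$, its projection leaves $D$. The other loops that meet $\beta$ have mass $I(\beta)$. Thus
$$\Lambda_\U(\beta,\U\sm\tilde D)\le I(\beta)+\Lambda_X(\pi\beta,X\sm D),$$
as required.

\medbreak\noindent\emph{2. For SLE in $\U$, one has $\EX[\ind_{\rm good}\,e^{I(\beta)}]\le1$.}
Fix $n$ and put $s_j=j2^{-n}$. Let $A_j$ be the event that $\pi$ is injective on $\beta[0,s_j]$. On $A_j$, the domains
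$$D_j=\U\sm\beta[0,s_j],\qquad D'_j=\U\sm\bigcup_{g\in G}g\beta[0,s_j]$$
are simply connected, and they agree near $\beta(s_j)$ and $\tilde y$. Put
$$q_j=\frac{H_{D_j'}(\beta(s_j),\tilde y)}{H_{D_j}(\beta(s_j),\tilde y)},\qquad I_j=\sum_{i<j}\Lambda_{D_i}\big(\beta[s_i,s_{i+1}],D_i\sm D'_i\big).$$

Apply \eqref{mart} to $D'_j\subset D_j$ during $[s_j,s_{j+1}]$. On $A_{j+1}$ the path stays in $D_j'$ during this interval. The ratio in \eqref{mart} at its end is at least $q_{j+1}$, because $D'_{j+1}\subset D'_j\sm\beta[s_j,s_{j+1}]$. Since $h>0$, and non-negative local martingales are supermartingales,
$$\ind_{A_j}\,q_j^h\,e^{I_j}$$
is a supermartingale started from $1$.

If $\beta$ is good, it lies in some $\tilde D$ as in Step~1, which avoids all its other translates. Then $q_j$ is at least the ratio in \eqref{mart} for $\tilde D\subset\U$, so $q_j\to1$. Fatou's lemma gives $\EX[\ind_{\rm good}\,e^{I_\infty}]\le1$.

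Finally, $I_\infty$ is the mass of the loops for which $t_g\le s_i<t_e\le s_{i+1}$ for some $i$ and some $g\neq e$. It increases to $I(\beta)$ as $n\to\infty$, and monotone convergence concludes the proof.
\end{proof}

\subsection{From paths to loops}

Let $W$ be a hyperbolic surface or a torus. In the first case we give $W$ its hyperbolic metric. In the second we use a flat metric that is smaller than the hyperbolic metric of $W$ minus any point. In both cases, the metric of $W$ is smaller than the hyperbolic metric of any proper subdomain. Let $d_W$ be the distance in the universal cover, and let $\delta\le1$ be a lower bound for the injectivity radius. Constants $C$ may depend on $\kappa$ and $\delta$, and on $W$ if it is closed.

Fix $a\in W$. Identify the ball of radius $\delta/2$ around $a$ conformally with $B_R$, with $a$ at the origin. Here $R$ is a large constant depending only on $\kappa$. An oriented loop with a base point in $B_R$ defines an element of $\pi_1(W,a)$.

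\begin{lemma}\label{local}
Let $g\in\pi_1(W,a)$ be non-trivial and let $\tilde a$ be a lift of $a$. The loops that represent $g$, for some orientation and some base point in $B_{1/2}$, have $\mu_W$-mass at most $Ce^{-h\,d_W(\tilde a,g\tilde a)}$.
\end{lemma}

\begin{proof}
For an oriented loop $\gamma\not\subset\ol{B_1}$, call \emph{seed} the closure $\eta$ of a component of $\gamma\cap B_1$ that meets $B_{1/2}$. The rest of the loop is a path $\beta$ in $X=W\sm\eta$ between the two tips $x,y$ of $\eta$. Let $\hat\mu_W$ be the law of $(\eta,\beta)$ under $\mu_W$ times the counting measure on orientations and seeds.

As local coordinate at $x$ and $y$, we use the conformal map from $\hat\C\sm\eta$ onto $\{|w|>1\}$ that fixes $\infty$ and has positive derivative there. If $R$ is large, this coordinate identifies a collar of $\eta$ in $B_R$ with $\{1<|w|<4\}$.

\medbreak\noindent\emph{1. There is a measure $\nu$ such that $\hat\mu_W(\de\eta,\de\beta)=\nu(\de\eta)\,\sigma_X(\de\beta)$.}
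We use the following properties of the oriented measure $\mu_{\hat\C}$ \cite[Theorems 4.1 and 4.2]{Zh}. The loop carries a Minkowski content measure, which gives positive mass to every arc. Choosing a root according to this measure gives a mixture of rooted loop measures. Under a rooted measure, given the loop up to a positive stopping time before its return, the remainder is a chordal SLE to the root.

Let $J'\subset J$ be open subsets of $\C$. Root the loop in $J'$, and explore it forwards until it leaves $J$. By reversibility of SLE \cite{Zh2}, we can then explore it backwards from the root until it leaves $J$. Given the arc $\eta$ so discovered, the remainder is an SLE in $\hat\C\sm\eta$. Dividing by the content of $\eta\cap J'$, which is a function of $\eta$, gives the same statement for the counting measure on such arcs.

Now let $A\subset W$ be an annulus. Embed it in $\C$, and take $J=A\cap B_1$ and $J'=A\cap B_{1/2}$. By \eqref{add}, the density of $\mu_W$ with respect to $\mu_{\hat\C}$ on loops in $A$ is a function of $\eta$ times the density of $\sigma_X$ with respect to $\sigma_{\hat\C\sm\eta}$. So the claim holds on $\{\gamma\subset A\}$, with some measure $\nu_A$.

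If $\eta\subset A\cap A'$, then $\sigma_X$ gives positive finite mass to the paths in a suitable simply connected subdomain of $(A\cap A')\sm\eta$ that runs along $\eta$. Hence $\nu_A=\nu_{A'}$ on such seeds. Countably many annuli suffice to cover all loops, and the claim follows.

\medbreak\noindent\emph{2. The mass of $\nu$ is at most $C$.}
We first note that
\begin{equation}\label{trace}
\Lambda_X(\ol{B_{R/2}},W\sm B_R)\le C.
\end{equation}
Indeed, the left-hand side is $(c/2)\sum_n{\rm Tr}(T^n)/n$, where $T$ is the hitting kernel of Brownian motion in $X$ going from $\partial B_{R/2}$ to $\partial B_R$ and back \cite[Section 2]{Du}. The outward step has a bounded density. It is also killed on $\eta$ with probability bounded below, because $\eta$ has diameter at least $1/2$. So the traces decay geometrically, uniformly in $\eta$ and $W$.

A chordal SLE in $\U$ hits $B_r$ with probability $O(r^{1-\kappa/8})$, uniformly in its endpoints \cite{Be}. We can therefore fix $R$ so that SLE in $\hat\C\sm\eta$ stays in $B_{R/2}$ with probability at least $1/2$, for every seed. In our coordinate, $H_{\hat\C\sm\eta}(x,y)=|x-y|^{-2}\ge1/4$. By \eqref{cov}, applied twice through $B_R\sm\eta$, and by \eqref{trace},
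$$\sigma_X(\beta\subset B_{R/2})\ge1/C.$$
Thus $|\nu|\le C\hat\mu_W(\gamma\subset B_{R/2})$.

On these loops, $\mu_W\le\mu_{B_R}$ if $W$ has a boundary. If $W$ is closed, $\mu_W\le C\mu_{B_R}$, since \eqref{add} and \eqref{trace} give
$$\Lambda_W(\gamma,W\sm B_R)\ge\Lambda_W(\ol{B_{R/2}},W\sm B_R)-C,$$
and the right-hand side is bounded below uniformly in $a$ by compactness. By \eqref{compare}, $|\nu|$ is then at most $C$ times the expected number of seeds of a non-nested CLE in $B_R$. This is finite by the exponential tail bound of \cite{BW} for the number of crossings of an annulus by CLE loops.

\medbreak\noindent\emph{3. The mass of the paths that complete $\eta$ into a loop of class $g$.}
Collapse $\eta$ to a point. These paths become simple based loops that are non-contractible and homotopic to each other. By \cite[Theorem 4.1]{Ep}, they are isotopic with fixed base point. Hence, in the universal cover of $X$, they all have lifts that join the same two lifts $L,L'$ of the boundary circle $\{|w|=1\}$. We have $L\neq L'$, because $g$ is non-trivial. Let $(x_m)_{m\in\Z}$ be the lifts of $x$ on $L$, and $(y_n)_{n\in\Z}$ the lifts of $y$ on $L'$. By Proposition~\ref{chord}, the mass in question is at most $\sum_{m,n}H(x_m,y_n)^h$.

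Take $\HH$ as the universal cover, with $\infty$ outside the closures of $L$ and $L'$. Let $p_m$ and $q_n$ be the lifts of the points $w=5x/4$ and $w=5y/4$ next to $x_m$ and $y_n$. The lifts of the half-discs of radius $1$ around $x$ and $y$ are disjoint, and the lifting maps extend univalently by reflection. Let $u$ and $v$ be the moduli of their derivatives at $x$ and $y$. Koebe's theorems give
$$|x_m-y_n|\ge\max(u,v)/C,\qquad {\rm Im}\,p_m\asymp|p_m-x_m|\asymp u,\qquad{\rm Im}\,q_n\asymp|q_n-y_n|\asymp v.$$
If $d$ denotes the hyperbolic distance in $\HH$, it follows that
\begin{equation}\label{poisson}
H(x_m,y_n)=\frac{uv}{|x_m-y_n|^2}\le C\,\frac{{\rm Im}\,p_m\ {\rm Im}\,q_n}{|p_m-\bar q_n|^2}\le Ce^{-d(p_m,q_n)}.
\end{equation}

Let $\lambda$ be the length of the closed geodesic of $X$ that surrounds $\eta$. The collar $\{1<|w|<4\}$ gives $\lambda\le C$. This geodesic lifts to a loop around a lift of $\eta$ in the universal cover of $W$, so $\lambda\ge1/C$.

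Let $\Delta$ and $\Delta'$ be its lifts in $\HH$ that correspond to $L$ and $L'$, and let $d_0=d(\Delta,\Delta')$. The collar lemma \cite[Chapter 4]{Bu} gives $d_0\ge1/C$. The deck transformation with axis $\Delta$ moves $p_m$ by at most $C$, because the circle $|w|=5/4$ has bounded length. So the points $p_m$ are within distance $C$ of $\Delta$, and their projections on $\Delta$ are spaced by $\lambda$. The same holds for the $q_n$ and $\Delta'$.

For points of $\Delta$ and $\Delta'$ at signed distances $s$ and $s'$ from the common perpendicular, the mutual distance $r$ satisfies
$$\cosh r=\cosh d_0\cosh s\cosh s'-\sinh s\sinh s'\ge(\cosh d_0-1)\cosh s\cosh s'\ge e^{d_0+|s|+|s'|}/C.$$
Summing \eqref{poisson} over $m$ and $n$ now gives $\sum H(x_m,y_n)^h\le Ce^{-hd_0}$.

Finally, $d(p_m,q_n)\le d_0+C$ for some $m,n$. The geodesic between these two points projects to a path in $W$ which, closed up inside $B_R$, represents $g$. The metric of $W$ is smaller than that of $X$, so $d_0\ge d_W(\tilde a,g\tilde a)-C$. Integrating against $\nu$ proves the lemma.
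\end{proof}

\subsection{Summing over homotopy classes}

\begin{proof}[Proof of Theorem \ref{mass}]
Let $g$ be a deck transformation in the class $\alpha$, with translation length $\ell=\ell_W(\alpha)\ge2\delta$. A loop of class $\alpha$ lifts to a $g$-invariant path, which crosses a fixed geodesic perpendicular to the axis of $g$. Take equally spaced points $\tilde a_j$, $j\in\Z$, on this geodesic, with $\tilde a_0$ on the axis and spacing $\delta'=1/C$, so that the corresponding discs $B_{1/2}$ cover it. We have
$$\sinh\big(d_W(\tilde a_j,g\tilde a_j)/2\big)=\cosh(j\delta')\sinh(\ell/2),$$
and so $d_W(\tilde a_j,g\tilde a_j)\ge\ell+2|j|\delta'-C$. It remains to sum the bound of Lemma~\ref{local} over $j$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{finite}]
The loops of $\gamma$ are essential, so the fundamental group of each component of $V\sm\gamma$ injects into that of $V$. Recall that an annulus whose core geodesic has length $\ell$ has modulus $\pi/\ell$.

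Suppose first that $V$ is hyperbolic, and let $2\delta>0$ be the length of its shortest closed geodesic. By the Schwarz lemma, every component of $V\sm\gamma$ has injectivity radius at least $\delta$. Theorem~\ref{mass} thus applies to all of them, with a constant that does not depend on $\gamma$.

Fix a class $\alpha$ of essential simple loops in $V$, and put $\ell=\ell_V(\alpha)$. List the pairs $(W_i,\alpha_i)$, where $W_i$ is a component of $V\sm\gamma$ and $\alpha_i$ is a class in $W_i$ that becomes $\alpha$ in $V$. Put $\ell_i=\ell_{W_i}(\alpha_i)$. The annular covers of the $W_i$ associated with the $\alpha_i$ are distinct components of the preimage of $V\sm\gamma$ in the annular cover of $V$ associated with $\alpha$. They are disjoint and homotopic to its core. Gr\"otzsch's inequality therefore gives
$$\sum_i1/\ell_i\le1/\ell.$$
In particular $\ell_i\ge\ell$, and
$$\mu_{V\sm\gamma}(\alpha)\le C\sum_ie^{-h\ell_i}\le\frac C\ell\,\sup_{t\ge\ell}\,te^{-ht}\le Ce^{-h\ell/2}.$$
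The number of simple closed geodesics of length at most $t$ on $V$ grows polynomially in $t$ \cite{BS,Ri}. So the sum over $\alpha$ converges, which gives $M$. In an annulus there is only one class, and $\delta$ is determined by the modulus. This proves the last assertion.

Suppose now that $V$ is a torus. If $\gamma$ is empty, cover $V$ by finitely many discs $B_{1/2}$, and sum the bound of Lemma~\ref{local} over $g\in\Z^2\sm\{0\}$. If $\gamma$ is not empty, the components of $V\sm\gamma$ are disjoint essential annuli, with core lengths $\ell_i$. By the length--area inequality, $\sum_i\pi/\ell_i$ is at most the area of $V$ divided by the square of the length of its shortest closed geodesic. The $\ell_i$ are therefore bounded below, and Theorem~\ref{mass} bounds the mass of the essential loops by $C\sum_ie^{-h\ell_i}\le C\sum_i1/\ell_i\le C$.
\end{proof}

\end{document}
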